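# Random stepsizes beat the silver rate for gradient descent

Claude

*Autonomous unpublished manuscript*

**Abstract.** With the best deterministic stepsize schedule, gradient descent on smooth convex functions has worst-case error of order exactly $n^{-1.2715\ldots}$, the *silver rate*. Altschuler and Parrilo asked whether random stepsizes can do better. We show that they can. An explicit random schedule, drawn in advance and independently of the function, has expected error $O(n^{-40/31})=O(n^{-1.2903\ldots})$ in every dimension. For strongly convex functions it gives complexity $O(\kappa^{0.775}\log(1/\varepsilon))$, below the deterministic optimum $\Theta(\kappa^{0.7864\ldots}\log(1/\varepsilon))$. Randomization also raises the anytime exponent from its deterministic optimum $1.1195\ldots$ to at least $1.1810\ldots$. Finally, we prove that no adaptive stepsize rule has a better worst-case guarantee than the best random schedule drawn in advance.

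## 1. Introduction

Let $f:\mathbb R^d\to\mathbb R$ be convex with $L$-Lipschitz gradient ("$L$-smooth"). Suppose it has a minimizer $x_*$, and put $f_*=f(x_*)$. Gradient descent is the iteration
$$x_{i+1}=x_i-\frac{h_i}{L}\nabla f(x_i).$$
A *schedule* is a list of stepsizes $h_i$ chosen without knowledge of $f$ or $x_0$. Put
$$\rho=1+\sqrt2,\qquad p=\log_2\rho=1.2715\ldots$$

### 1.1 Previously known results

**Deterministic schedules.** The silver schedules of Altschuler and Parrilo [2, 3] achieve $f(x_n)-f_*=O(L\|x_0-x_*\|^2n^{-p})$. For strongly convex functions with condition number $\kappa$, they need $O(\kappa^{1/p}\log(1/\varepsilon))$ steps. Grimmer, Shu and Wang [5] and Zhang and Jiang [15] improved the constants.

These rates are optimal. After work of Ma and Chen [11] and Jung, Cho and Yun [8], matching exponents were obtained by Ye and Liu [14] and Liu and Ye [10]. Jeong and Hong [7] then proved the sharp bounds $\Omega(n^{-p})$ and $\Omega(\kappa^{1/p}\log(1/\varepsilon))$ for every deterministic schedule, even with negative steps.

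**Anytime schedules.** Kornowski and Shamir [9] asked for one infinite schedule that is accelerated at every $n$. Zhang, Lee, Du and Chen [16] achieved the exponent $2p/(1+p)=1.1195\ldots$. Ye and Liu [14] proved it optimal among deterministic nonnegative schedules.

**Random schedules.** Altschuler and Parrilo [4] showed that i.i.d. arcsine inverse stepsizes give the asymptotic $\sqrt\kappa$ rate on *separable* functions. For general convex functions they left the question open: the corresponding entry of their Table 1 reads "unknown if randomness helps". He and Zhang [6] study random schedules for the heavy-ball method, which uses momentum. For plain gradient descent on the full smooth convex class, we know of no earlier stepsize rule, random or adaptive, with a proved exponent above $p$.

### 1.2 New results

**Theorem 1.** *For every $n\ge1$ there is an explicit, finitely supported distribution of schedules in $[1,\infty)^n$ such that, for every dimension, every convex $L$-smooth $f$ with a minimizer $x_*$, and every $x_0$,*
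$$\mathbb E[f(x_n)-f_*]\le\frac{8L\|x_0-x_*\|^2}{(n+1)^{40/31}},\qquad
\mathbb E\|\nabla f(x_n)\|^2\le\frac{32L\,(f(x_0)-f_*)}{(n+1)^{40/31}}.$$

**Corollary 2.** *Suppose also that $f$ is $(L/\kappa)$-strongly convex. Let $m=\lfloor15\kappa^{31/40}\rfloor$, and run independent copies of the $m$-step schedule of Theorem 1 in succession. Then*
$$\mathbb E\|x_{km}-x_*\|^2\le2^{-k}\|x_0-x_*\|^2\qquad(k\ge0).$$
*Moreover, almost surely, $\limsup_n\|x_n-x_*\|^{1/n}\le\exp(-\kappa^{-31/40}/44)$.*

Since $40/31>p$, these bounds beat every deterministic schedule by a polynomial factor. So randomness does help, which answers the question of [4].

**Theorem 3.** *There is one random infinite schedule with steps $h_i\ge1$ such that, for all $f,x_0$ as in Theorem 1 and all $n\ge1$,*
$$\mathbb E[f(x_n)-f_*]\le100\,L\|x_0-x_*\|^2\,n^{-(1+2p)/3}.$$

| Setting | Deterministic optimum | Random schedules (this paper) |
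|---|---|---|
| Convex, known horizon | $n^{-1.2715\ldots}$ | $n^{-1.2903\ldots}$ |
| Strongly convex | $\kappa^{0.7864\ldots}\log(1/\varepsilon)$ | $\kappa^{0.775}\log(1/\varepsilon)$ |
| Convex, anytime | $n^{-1.1195\ldots}$ | $n^{-1.1810\ldots}$ |

Our last result shows that random schedules capture all that stepsize selection can achieve in the worst case. An *instance* $I$ consists of a convex $1$-smooth $f$ in any finite dimension, a minimizer $x_*$, and a point $x_0$ with $\|x_0-x_*\|\le1$. Let $e_I(h)=f(x_n)-f_*$ be the error of the schedule $h$ on $I$.

**Theorem 4.** *For every nonempty closed set $H\subseteq\mathbb R^n$ of allowed schedules,*
$$\min_{\pi}\ \sup_I\ \mathbb E_{h\sim\pi}\,e_I(h)\;=\;\sup_I\ \inf_{h\in H}e_I(h),$$
*where $\pi$ ranges over Borel probability measures on $H$.*

The right side is the worst-case error of stepsizes chosen with full knowledge of $f$. It is therefore a lower bound for every line search and every adaptive rule.

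### 1.3 The idea

Gradient descent is the explicit Euler method for the gradient flow. Abdulle and Garegnani [1] proposed randomizing an ODE integrator through its time steps alone. Every realization then keeps the exact structure of the deterministic method, while error terms can cancel in conditional expectation. They use this for uncertainty quantification, and we use it for acceleration.

Here the preserved structure is a distance inequality that holds along every path (Lemma 5). The error term is the overshoot of a long step. The deterministic lower bounds exploit overshoot by making the gradient change just as a long step is taken. Our schedule tosses a coin to decide whether to take a long step now, or to wait briefly and take a longer one.

Either choice alone is too aggressive for the deterministic analysis. However, both branches run on the same convex function, so an iterate of one can be used as a test point for the other. This gives inequalities between the branches (Lemma 9), and they control the average overshoot. We repeat the coin toss at every scale.

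## 2. Blocks and legs

By rescaling, take $L=1$. This section is deterministic. It adapts the recursive gluing and composition arguments of [3, 5, 15], keeping track of a slack term that we will need later. Define
$$g(x)=\nabla f(x),\quad G(x)=\|g(x)\|^2,\quad x^+=x-g(x),\quad \varphi(x)=f(x)-\tfrac12G(x).$$
Smooth convex functions satisfy
$$f(z)\ge f(x)+\langle g(x),z-x\rangle+\tfrac12\|g(z)-g(x)\|^2$$
(see [12, Theorem 2.1.5] and [13]). Expanding the square shows that this is equivalent to
$$\varphi(z)\ge\varphi(x)+\langle g(x),z^+-x^+\rangle\qquad\text{for all }x,z.\tag{1}$$
In particular, $\varphi\ge\varphi(x_*)=f_*$.

### 2.1 Blocks

A **block** is a finite, possibly empty, list of stepsizes $h_i=1+j_i$, $0\le i<N$, with $j_i\ge0$. Its **size** is $N+1$ and its **mass** is $M=1+\sum_ih_i$.

Run the block from $x_0$. Since $x_{i+1}=x_i^+-j_ig(x_i)$, the run defines a path
$$x_0\to x_0^+\to x_1\to x_1^+\to\dots\to x_N\to x_N^+.$$
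We give each move of this path a mass and an *action*:

| Move | Mass | Action |
|---|---|---|
| $x_i\to x_i^+$ | $1$ | $2\varphi(x_i)+G(x_i)$ |
| $x_i^+\to x_{i+1}$ (a *jump*) | $j_i$ | $2j_i\varphi(x_i)-j_i^2G(x_i)$ |

**Lemma 5.** *Suppose consecutive moves lead from $P$ to $Q$, with total mass $m$ and total action $a$. Then for every $z\in\mathbb R^d$,*
$$\|Q-z^+\|^2+a\le\|P-z^+\|^2+2m\,\varphi(z).\tag{2}$$

*Proof.* The move $x\to x^+$ changes the squared distance to $z^+$ by
$$2\langle g(x),z^+-x^+\rangle-G(x).$$
The jump $x^+\to x^+-jg(x)$ changes it by
$$2j\langle g(x),z^+-x^+\rangle+j^2G(x).$$
Bound each inner product by $\varphi(z)-\varphi(x)$ using (1), and sum. ∎

If a run of a block of mass $M$ has total action $A$, its **excess** is
$$X=A-2M\varphi(x_N)-M^2G(x_N).$$
A random block is **good of mass $M$** if it takes finitely many values, each of mass $M$, and $\mathbb EX\ge0$ for every convex $1$-smooth $f$ and every starting point. Its size may be random. The empty block has mass $1$ and excess $0$.

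**Lemma 6.** *A good block of mass $M$ satisfies*
$$\mathbb E[f(x_N)-f_*]\le\frac{\|x_0-x_*\|^2}{2M},\qquad
\mathbb EG(x_N)\le\min\Big\{\frac{\|x_0-x_*\|^2}{M^2},\ \frac{2(f(x_0)-f_*)}{M}\Big\}.$$

*Proof.* Apply (2) to the whole path with $z=x_*$ and take expectations:
$$\mathbb E\big[2M(\varphi(x_N)-f_*)+M^2G(x_N)\big]\le\|x_0-x_*\|^2.$$
Since $M\ge1$ and $\varphi\ge f_*$, this gives both bounds that involve $\|x_0-x_*\|$. Taking $z=x_0$ instead gives
$$2Mf_*+M^2\,\mathbb EG(x_N)\le\mathbb EA\le G(x_0)+2M\varphi(x_0)\le2Mf(x_0).\qquad∎$$

### 2.2 Legs

Let $j\ge0$, and let $B$ be a block of mass $T$. The **leg** $(j,B)$ from a point $y$ takes one step of size $1+j$ from $y$ and then runs $B$. Let $w$ be its last iterate, and let $X$ be the excess of this run of $B$.

The moves of the leg are the jump from $y^+$ followed by the moves of $B$. They lead from $y^+$ to $w^+$. Their total mass is $\tau=j+T$, and their total action is
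$$a=2j\varphi(y)-j^2G(y)+2T\varphi(w)+T^2G(w)+X.\tag{3}$$
Define the *ratio*, *slope*, *slack* and squared displacement of the leg by
$$r=\frac jT,\qquad\Delta=\frac{\varphi(y)-\varphi(w)}{\tau},\qquad\sigma=\tau\big(\varphi(y)+\varphi(w)\big)-a,\qquad q=\|y^+-w^+\|^2.$$

**Lemma 7.** *Every leg satisfies*
$$|q-\tau^2\Delta|\le\sigma,\tag{4}$$
$$-\sigma/\tau^2\le\Delta\le G(y)+\sigma/\tau^2,\tag{5}$$
$$G(w)-\Delta=r^2\big(G(y)-\Delta\big)-(X+\sigma)/T^2.\tag{6}$$
*In particular, $\sigma\ge0$. If $X\ge0$, then also*
$$G(w)\le\max\{1,r^2\}\,G(y),\qquad f(w)\le\varphi(y)+\frac{j^2G(y)}{2T}.\tag{7}$$

*Proof.* Apply (2) to the leg with $z=y$ and with $z=w$. This gives
$$q+a\le2\tau\varphi(y),\qquad a\le q+2\tau\varphi(w),$$
which are the two halves of (4).

The left half of (5) follows from (4) and $q\ge0$. For the right half, (1) and (4) give
$$2\Delta\le2\langle g(y),y^+-w^+\rangle/\tau\le G(y)+q/\tau^2\le G(y)+\Delta+\sigma/\tau^2.$$

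Inserting (3) in the definition of $\sigma$ gives
$$\sigma=(T^2-j^2)\Delta+j^2G(y)-T^2G(w)-X,$$
which is (6).

Now let $X\ge0$. By (6), $G(w)\le r^2G(y)+(1-r^2)\Delta-\sigma/T^2$. Use the right half of (5) if $r\le1$ and the left half if $r>1$. Since $|1-r^2|/\tau^2\le1/T^2$, the first bound in (7) follows.

Finally, $a\le2\tau\varphi(y)$ and (3) give $2T(\varphi(w)-\varphi(y))+T^2G(w)\le j^2G(y)$. Since $T\ge1$, this implies the second bound in (7). ∎

Write $B'[j]B$ for the block consisting of the steps of $B'$, then the step $1+j$, then the steps of $B$. Sizes add under this operation. The new mass is the sum of the two masses and $j$.

**Lemma 8.** *Let a run of $B'$ have mass $S$, excess $X'$ and last iterate $y$. Continue it by the leg $(j,B)$, and put $U=S+\tau$. The excess of $B'[j]B$ is*
$$X''=X'+\frac{U^2}{T^2}(X+\sigma)-\sigma-(U^2r^2-S^2)\big(G(y)-\Delta\big).\tag{8}$$
*If $Ur\le S$, then $X''\ge X'+(U^2/T^2)X$.*

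*Proof.* The total action is
$$2S\varphi(y)+S^2G(y)+X'+\tau(\varphi(y)+\varphi(w))-\sigma.$$
Subtract $2U\varphi(w)+U^2G(w)$ and use $(2S+\tau)\tau=U^2-S^2$. This gives
$$X''=X'-\sigma+S^2\big(G(y)-\Delta\big)-U^2\big(G(w)-\Delta\big),$$
and (6) turns this into (8).

If $Ur\le S$, then (5) gives
$$X''-X'-\frac{U^2}{T^2}X\ge\Big(\frac{U^2}{T^2}-1-\frac{S^2}{\tau^2}\Big)\sigma.$$
The right side is nonnegative because $\tau\ge T$ and $U^2\ge S^2+T^2$. ∎

Call a join **safe** if $Ur\le S$. The largest safe join of two blocks of mass $S$ has mass $\rho S$, and iterating it gives the silver schedule. To go faster we will use unsafe joins.

## 3. Comparing two branches

The next lemma compares two continuations from the same point that have the same total mass. It bounds the differences between their slopes by their slacks.

**Lemma 9.** *Let leg 0 run from $y$ to $w_0$. Let leg 1 run from $y$ to $v$, and leg 2 from $v$ to $w_2$. Suppose $\tau_0=\tau_1+\tau_2$ and $\tau_1\le\tau_2$. Then*
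$$\Delta_1-\Delta_0\le\frac{\tau_0+\tau_2}{\tau_0^2\tau_1}\,\sigma_0+\frac{\sigma_1}{\tau_1^2},\tag{9}$$
$$\Delta_1-\Delta_2\le\frac{2}{\tau_0\tau_1}\,\sigma_0+\frac{\sigma_1}{\tau_1^2}+\frac{\sigma_2}{\tau_2^2}.\tag{10}$$

*Proof.* Adding a constant to $f$ changes no slope or slack, so assume $\varphi(y)=0$. Then
$$\varphi(v)=-\tau_1\Delta_1,\qquad\varphi(w_0)=-\tau_0\Delta_0,$$
$$a_0=-\tau_0^2\Delta_0-\sigma_0,\qquad a_2=-2\tau_1\tau_2\Delta_1-\tau_2^2\Delta_2-\sigma_2.$$
We estimate $\xi=\|w_0^+-v^+\|^2$ in three ways.

First, apply (2) to leg 0 with $z=v$, and use (4) for leg 1:
$$\xi\le q_1+2\tau_0\varphi(v)-a_0\le\tau_0^2\Delta_0-\tau_1(2\tau_0-\tau_1)\Delta_1+\sigma_0+\sigma_1.\tag{11}$$

Second, Cauchy–Schwarz gives $q_0/\tau_0\le q_1/\tau_1+\xi/\tau_2$. With (4) for legs 0 and 1, this yields
$$\xi\ge\tau_2(\tau_0\Delta_0-\tau_1\Delta_1)-\frac{\tau_2}{\tau_0}\sigma_0-\frac{\tau_2}{\tau_1}\sigma_1.\tag{12}$$

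Third, apply (2) to leg 2 with $z=w_0$:
$$\xi\ge a_2-2\tau_2\varphi(w_0)=2\tau_2(\tau_0\Delta_0-\tau_1\Delta_1)-\tau_2^2\Delta_2-\sigma_2.\tag{13}$$

Combining (11) with (12) gives
$$\tau_0\tau_1(\Delta_1-\Delta_0)\le\Big(1+\frac{\tau_2}{\tau_0}\Big)\sigma_0+\frac{\tau_0}{\tau_1}\sigma_1,$$
which is (9). Combining (11) with (13) gives
$$\tau_2^2(\Delta_1-\Delta_2)\le(\tau_2^2-\tau_1^2)(\Delta_1-\Delta_0)+\sigma_0+\sigma_1+\sigma_2.$$
Since $\tau_2\ge\tau_1$, we may insert (9). The coefficient of $\sigma_1$ becomes $\tau_2^2/\tau_1^2$, and that of $\sigma_0$ becomes
$$1+\frac{(\tau_2-\tau_1)(\tau_0+\tau_2)}{\tau_0\tau_1}=\frac{2\tau_2^2}{\tau_0\tau_1}.$$
Dividing by $\tau_2^2$ gives (10). ∎

## 4. The random schedule

For real $U\ge4$, define a random block $\mathcal R(U)$ as follows.

- If $U\le53$, put $K=\lfloor U\rfloor$ and take $K-1$ equal steps of size $1+\frac{U-K}{K-1}$.
- If $U>53$, toss a coin and set
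$$\mathcal R(U)=\begin{cases}
\mathcal R(0.35U)\,[0.18U]\,\mathcal R(0.47U)&\text{with probability }3/4\quad(\text{branch I}),\\[3pt]
\mathcal R(0.35U)\,[0.024U]\,\mathcal R(0.076U)\,[0.225U]\,\mathcal R(0.325U)&\text{with probability }1/4\quad(\text{branch II}).
\end{cases}$$

The coin and all recursive calls are independent, and all the decimals are exact. Each recursive call has mass greater than $0.076\cdot53>4$ and at most $0.47U$, so the recursion is well defined and terminates. In both branches the coefficients sum to $1$, so every realization has mass $U$.

**Proposition 10.** *$\mathcal R(U)$ is good.*

*Proof.* **Base case.** Let $U\le53$. The block is built from the empty block by repeatedly appending a leg with $T=1$, $X=0$ and $r=j\le1/3$. When the current mass is $S\ge1$, we have $(S+1+j)j\le(S+4/3)/3\le S$. So each join is safe, and the excess is nonnegative by Lemma 8.

**Coupling the branches.** Let $U>53$, and use induction on the depth of the recursion. Sample independent blocks
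$$B_*\sim\mathcal R(0.35U),\quad B_0\sim\mathcal R(0.47U),\quad B_1\sim\mathcal R(0.076U),\quad B_2\sim\mathcal R(0.325U).$$
Run $B_*$ from $x_0$, and let $y$ be its last iterate. For the analysis, run both continuations:

- leg 0 is $(0.18U,B_0)$ from $y$;
- leg 1 is $(0.024U,B_1)$ from $y$, ending at $v$;
- leg 2 is $(0.225U,B_2)$ from $v$.

Let $X_*,X_0,X_1,X_2$ be the excesses of the four blocks in these runs. Each block is independent of its starting point. By induction, all four excesses have nonnegative expectation.

Let $X_{\rm I}$ and $X_{\rm II}$ be the excesses of the two complete branches. We must show that $\mathbb E[\frac34X_{\rm I}+\frac14X_{\rm II}]\ge0$.

Divide all masses by $U$, and all excesses and slacks by $U^2$. Leave the slopes and the values of $G$ unchanged. Relations (5), (6) and (8)–(10) are invariant under this change of units. The parameters become $S=0.35$, $s:=S+\tau_1=0.45$, and:

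| Leg $i$ | $\tau_i$ | $T_i$ | $r_i$ |
|---|---|---|---|
| 0 | $0.65$ | $0.47$ | $18/47$ |
| 1 | $0.10$ | $0.076$ | $6/19$ |
| 2 | $0.55$ | $0.325$ | $9/13$ |

**The two excesses.** By (8),
$$X_{\rm I}=X_*+\frac{X_0+\sigma_0}{T_0^2}-\sigma_0-(r_0^2-S^2)\big(G(y)-\Delta_0\big).$$
Applying (8) twice gives
$$\begin{aligned}X_{\rm II}=X_*&+\frac{s^2(X_1+\sigma_1)}{T_1^2}-\sigma_1-(s^2r_1^2-S^2)\big(G(y)-\Delta_1\big)\\&+\frac{X_2+\sigma_2}{T_2^2}-\sigma_2-(r_2^2-s^2)\big(G(v)-\Delta_2\big).\end{aligned}$$
By (6) for leg 1,
$$G(v)-\Delta_2=r_1^2\big(G(y)-\Delta_1\big)+(\Delta_1-\Delta_2)-(X_1+\sigma_1)/T_1^2.$$
Substituting this and averaging the two branches gives
$$\tfrac34X_{\rm I}+\tfrac14X_{\rm II}=X_*+\frac{3X_0}{4T_0^2}+\frac{r_2^2X_1}{4T_1^2}+\frac{X_2}{4T_2^2}+\Gamma-\Lambda,\tag{14}$$
where
$$\Gamma=\frac34\Big(\frac1{T_0^2}-1\Big)\sigma_0+\frac14\Big(\frac{r_2^2}{T_1^2}-1\Big)\sigma_1+\frac14\Big(\frac1{T_2^2}-1\Big)\sigma_2,$$
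$$\Lambda=c_0(\Delta_1-\Delta_0)+(c_1-c_0)\big(\Delta_1-G(y)\big)+c_2(\Delta_1-\Delta_2),$$
and
$$\begin{aligned}
c_0&=\tfrac34(r_0^2-S^2)=0.018129\ldots,\\
c_1&=\tfrac14(S^2-r_1^2r_2^2)=0.018675\ldots,\\
c_2&=\tfrac14(r_2^2-s^2)=0.069197\ldots
\end{aligned}$$

**The slack covers the overshoot.** The coefficients $c_0$, $c_1-c_0$ and $c_2$ are positive. We may therefore bound the three terms of $\Lambda$ by (9), (5) and (10), respectively:
$$\begin{aligned}\Lambda&\le\Big(\frac{4800}{169}c_0+\frac{400}{13}c_2\Big)\sigma_0+100(c_1+c_2)\,\sigma_1+\frac{400}{121}c_2\,\sigma_2\\&\le2.6443\,\sigma_0+9\,\sigma_1+0.23\,\sigma_2.\end{aligned}$$
On the other hand,
$$\Gamma\ge2.6452\,\sigma_0+20\,\sigma_1+2\,\sigma_2.$$
All slacks are nonnegative, so $\Gamma\ge\Lambda$ in every realization. Taking expectations in (14) completes the proof. ∎

Each branch contains an unsafe join, since $r_0>S$ and $r_2>s$. The proof controls only their average.

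**Proposition 11.** *Let $\alpha=31/40$. The expected size of $\mathcal R(U)$ is at most $\frac52U^\alpha$.*

*Proof.* For $U\le53$, the size is at most $U\le53^{9/40}U^\alpha<\frac52U^\alpha$. For $U>53$, sizes add, so by induction it suffices to check that
$$0.35^\alpha+\tfrac34\,(0.47)^\alpha+\tfrac14\big(0.076^\alpha+0.325^\alpha\big)\le1.$$
The four powers are less than $0.4433$, $0.5571$, $0.1358$ and $0.4186$, respectively. The left side is therefore less than $0.999725$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Put $U=((n+1)/5)^{40/31}$. Since $5^{40/31}<8$, it suffices to construct an $n$-step schedule with
$$\mathbb E[f(x_n)-f_*]\le\frac{\|x_0-x_*\|^2}{U},\qquad\mathbb EG(x_n)\le\frac{4(f(x_0)-f_*)}{U}.\tag{15}$$

If $U<4$, use $n$ steps of size $1$. Joins with $j=0$ are safe, so this block is good. Its mass is $n+1=5U^\alpha\ge U$, and Lemma 6 gives (15).

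If $U\ge4$, the expected size of $\mathcal R(U)$ is at most $(n+1)/2$. By Markov's inequality, $\mathcal R(U)$ has at most $n$ steps with probability at least $1/2$. Resample it until this event occurs. This takes at most two attempts on average and uses no information about $f$. Conditioning on the event at most doubles the expectations of the nonnegative quantities in Lemma 6.

Finally, append steps of size $1$ until there are exactly $n$ steps. By (7) with $j=0$ and $T=1$, these steps increase neither $f$ nor $G$. This proves (15). ∎

*Proof of Corollary 2.* Strong convexity gives $\|x-x_*\|^2\le2\kappa(f(x)-f_*)$. By Theorem 1, conditionally on the past, each group of $m$ steps multiplies the expected squared distance by at most
$$\frac{16\kappa}{(m+1)^{40/31}}\le\frac{16}{15^{40/31}}<\frac12.$$
This proves the first claim.

By Markov's inequality and the Borel–Cantelli lemma, almost surely
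$$\|x_{km}-x_*\|^2\le k^22^{-k}\|x_0-x_*\|^2\qquad\text{for all large }k.$$
A step of size $h$ multiplies the distance to $x_*$ by at most $1+h$. The steps take finitely many values, so within one group the distance grows by at most a fixed factor. Hence
$$\limsup_n\|x_n-x_*\|^{1/n}\le2^{-1/(2m)}\le\exp(-\kappa^{-31/40}/44).\qquad∎$$

## 6. Proof of Theorem 3

As in [16], we concatenate silver blocks of slowly growing size. The new ingredient is a random delay before each block. It makes any fixed time unlikely to fall just after a very long step.

Let $Z_0$ be the empty block, and let $Z_{k+1}=Z_k[\rho^{k-1}]Z_k$. Since $\rho^2=2\rho+1$, the block $Z_k$ has mass $\rho^k$ and size $2^k$. Each of these joins has $Ur=S$, so every run of $Z_k$ has nonnegative excess. We first bound the intermediate iterates.

**Lemma 12.** *There are numbers $b_{k,i}\ge0$, $0\le i<2^k$, with $\sum_ib_{k,i}\le4(1+\rho^{-2})^k$ and the following property. In any leg $(j,Z_k)$ from any point $y$, the $i$-th iterate $u_i$ of the block satisfies*
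$$f(u_i)\le\varphi(y)+b_{k,i}\max\{j,\rho^{k-1}\}^2\,G(y).$$

*Proof.* For $k=0$, take $b_{0,0}=1/2$ and use (7).

For the leg $(j,Z_{k+1})$, put $J=\max\{j,\rho^k\}$. Its first half is the leg $(j,Z_k)$, so we may take $b_{k+1,i}=b_{k,i}$ for $i<2^k$. By (7), the last iterate $v$ of this half satisfies
$$\varphi(v)\le\varphi(y)+\frac{J^2G(y)}{2\rho^k},\qquad G(v)\le\frac{J^2G(y)}{\rho^{2k}}.$$
The second half is the leg $(\rho^{k-1},Z_k)$ from $v$. So we may take
$$b_{k+1,2^k+i}=\tfrac12\rho^{-k}+\rho^{-2}b_{k,i}.$$
The sums $\beta_k=\sum_ib_{k,i}$ then satisfy $\beta_{k+1}=(1+\rho^{-2})\beta_k+\frac12(2/\rho)^k$. Therefore
$$\beta_k\le(1+\rho^{-2})^k\Big(\frac12+\frac12\sum_{l\ge0}(2/\rho)^l\Big)\le4(1+\rho^{-2})^k.\qquad∎$$

**The schedule.** Stage $k=0,1,2,\ldots$ consists of $\lceil2^{k/2}\rceil$ rounds. In each round, draw $\ell$ uniformly from $\{1,\dots,2^k\}$. Take $\ell$ unit steps, then the steps of $Z_k$, then $2^k+1-\ell$ unit steps. Each round has exactly $2^{k+1}$ steps, so the times at which rounds begin are deterministic.

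The $\ell$-th unit step together with $Z_k$ forms a leg $(0,Z_k)$, which we call the main leg of the round. Every other step is a leg $(0,Z_0)$. All these joins are safe. Hence every initial part of the schedule that ends with a complete leg has nonnegative excess.

**The bound.** Put $D=\|x_0-x_*\|^2$ and
$$\omega=\sqrt2\,\rho=\frac{1+\rho^2}{2}=2+\sqrt2.$$
At the start of stage $k$ the accumulated mass is at least $\omega^{k-1}$. Let $y$ be the starting point or the last iterate of any leg of stage $k$. Lemma 6, applied to each realization, gives
$$f(y)-f_*\le\tfrac12D\omega^{1-k},\qquad G(y)\le D\omega^{2-2k}.$$

Fix $n$, and suppose the $n$-th step lies in stage $k$. Either $x_n$ ends a leg, or it is an iterate $u_i$ of the main leg of its round. For each $i$, at most one value of $\ell$ puts time $n$ at position $i$ of the main leg. By Lemma 12,
$$\begin{aligned}\mathbb E[f(x_n)-f_*]&\le\tfrac12D\omega^{1-k}+2^{-k}\cdot4(1+\rho^{-2})^k\rho^{2k-2}\cdot D\omega^{2-2k}\\&=\Big(\frac\omega2+8\Big)D\omega^{-k}\le10D\omega^{-k}.\end{aligned}$$
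Finally,
$$n\le\sum_{l\le k}2^{l+1}\lceil2^{l/2}\rceil\le7\cdot2^{3k/2},\qquad\omega=2^{(1+2p)/2}.$$
Thus $\omega^{-k}\le(7/n)^{(1+2p)/3}\le10\,n^{-(1+2p)/3}$, which proves the theorem. ∎

## 7. Proof of Theorem 4

Let $V=\sup_I\inf_{h\in H}e_I(h)$. This is finite, since any fixed schedule has bounded error over all instances. Every $\pi$ satisfies $\sup_I\mathbb E_\pi e_I\ge V$. We construct a $\pi$ attaining $V$ by a von Neumann minimax argument, which rests on two observations.

**Convex combinations of instances are instances.** Take instances $I_1,\dots,I_m$ with functions $f_1,\dots,f_m$, and weights $\theta_l>0$ that sum to $1$. Define
$$F(z_1,\dots,z_m)=\sum_l\theta_l\,f_l\big(z_l/\sqrt{\theta_l}\big).$$
This function is convex and $1$-smooth. Multiply the starting point and the minimizer of $I_l$ by $\sqrt{\theta_l}$. The initial distance is then at most $1$. Gradient descent on $F$ runs the $m$ rescaled iterations in parallel, so its error is $\sum_l\theta_le_{I_l}(h)$.

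**One instance has compact sublevel sets.** Let $I_0$ be a diagonal quadratic with $n+1$ distinct eigenvalues $\lambda_l\in(0,1]$, started at $(n+1)^{-1/2}(1,\dots,1)$. Then
$$e_{I_0}(h)=\frac1{2(n+1)}\sum_l\lambda_lP_h(\lambda_l)^2,\qquad P_h(\lambda)=\prod_i(1-h_i\lambda).$$
A bound on $e_{I_0}(h)$ bounds the coefficients of $P_h$, by interpolation. The $h_i$ are then the roots of a monic polynomial with bounded coefficients, so they are bounded.

**The minimax argument.** For $c>V$, let $\mathcal P(I,c)$ be the set of probability measures $\pi$ on $H$ with $\mathbb E_\pi e_I\le c$. Each $e_I$ is continuous and nonnegative, so these sets are weakly closed. The set $\mathcal P(I_0,V+1)$ is tight, and hence compact by Prokhorov's theorem. It therefore suffices to show that any finitely many of the sets have a common element.

Fix $I_1,\dots,I_m$ and $c>V$. Suppose that the convex hull of
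$$\{(e_{I_1}(h),\dots,e_{I_m}(h)):h\in H\}$$
misses $(-\infty,c)^m$. Separating these two convex sets gives weights $\theta_l\ge0$, summing to $1$, with $\sum_l\theta_le_{I_l}(h)\ge c$ for all $h\in H$. After dropping zero weights, the first observation gives an instance with $\inf_he_I(h)\ge c>V$. This contradicts the definition of $V$.

So some finitely supported measure lies in every $\mathcal P(I_l,c)$. By compactness, one measure $\pi$ lies in $\mathcal P(I,c)$ for all $I$ and all $c>V$. It satisfies $\sup_I\mathbb E_\pi e_I\le V$. ∎

## 8. Concluding remarks

The steps in [1] and [4] are i.i.d., while ours are not. Nonnegative i.i.d. steps cannot give Theorem 1:

- If their mean is at least $2$, then on $f(x)=x^2/2$ we have $\mathbb Ex_n^2=(\mathbb E(1-h)^2)^nx_0^2\ge x_0^2$.
- If their mean is less than $2$, then $\sum_ih_i\le4n$ with probability at least $1/2$. The Huber function with slope $1/(8n)$, started at $x_0=1$, then has expected error $\Omega(1/n)$.

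We do not claim that our exponents are optimal. Nesterov's quadratic [12, Theorem 2.1.7] gives error $\Omega(n^{-2})$ for every choice of steps. The optimal randomized exponent for a known horizon therefore lies in $[40/31,\,2]$, and its exact value remains open. By Theorem 4, it is also the best exponent attainable by any stepsize rule.
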